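\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\va{\mathbf a}
\def\vb{\mathbf b}
\def\la{\lessapprox}
\def\ga{\gtrapprox}
\def\eps{\varepsilon}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Log}{Log}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{Descent to binary cubic forms, and the number of elliptic curves of bounded conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of elliptic curves over~$\Q$ of conductor at most~$X$ is $O(X^{1-\delta})$ for an absolute constant $\delta>0$. This improves the bound $O(X^{1+\eps})$ of Duke and Kowalski, and shows that the conductors of elliptic curves have density zero. A bound of the same shape follows for the total number of points on these curves which are integral away from the bad primes. Neither the $abc$ conjecture nor Vojta's conjecture is used. A descent turns each curve into a solution of a cubic Thue--Mahler equation whose set of primes moves with the form. The main new ingredient is an auxiliary polynomial which shows that a family of nearby forms cannot carry many such solutions.
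\end{abstract}

\tableofcontents

\section{Introduction}\label{section:1}
In this article we prove that there is an absolute constant $\delta>0$ such that
\begin{align}\label{eq:main}
\#\{E/\Q \colon N_E\le X\}\ll X^{1-\delta},
\end{align}
where elliptic curves are counted up to isomorphism over~$\Q$, and $N_E$ is the conductor. Thus the average number of elliptic curves of conductor~$N$ is zero, and almost no integer is a conductor. No restriction is placed on the height, the discriminant or the reduction types of the curves.

Our starting point is the work of Kim \cite{Kim}. He uses a descent map to describe the $S$-integral points of the punctured universal elliptic curve by binary forms. He then bounds the average number of integral points by multiplying the number of forms by an upper bound for the number of solutions of each Thue equation. He notes that the argument does not reach $S$-integral points, and that a typical equation may have far fewer solutions than the upper bound allows. For fixed~$S$ and the ordering by height, Alp\"oge and Ho \cite{AH} later showed that the average is bounded. For the ordering by conductor both difficulties return, since $S$ now moves with the curve and one must show that most of the equations have no solution at all. From \eqref{eq:main} we will deduce, for a smaller $\delta>0$, that
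\begin{align}\label{eq:points}
\sum_{N_E\le X}\#(E\setminus O)(\Z[1/6N_E])\ll X^{1-\delta}.
\end{align}

The left side of \eqref{eq:main} is $\gg X^{5/6}$ by Fouvry, Nair and Tenenbaum \cite{FNT}, and Watkins \cite{Watkins} predicts that it is asymptotic to $cX^{5/6}$. Building on Brumer and Silverman \cite{BS}, Duke and Kowalski \cite{DK} proved the upper bound $X^{1+\eps}$. Shankar, Shankar and Wang \cite{SSW} obtained asymptotic formulas for families in which the $j$-invariant is small and the discriminant is controlled by the conductor. Chan and Koymans \cite{CK} counted curves by discriminant under the $abc$ conjecture, and unconditionally in a restricted range of~$c_4$.

Very recently Jeong, Oh and Park \cite{JOP} deduced the formula of Watkins from Vojta's truncated height inequality for higher dimensional varieties. They report having first investigated whether the $abc$ conjecture implies \eqref{eq:main}. A proof of Vojta's inequality was announced by OpenAI in December 2026, and according to \cite{Barquero} it is still being examined. If it is confirmed, then \cite{JOP} gives more than \eqref{eq:main}. Our proof is independent of that announcement, and uses only classical methods.

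The strategy is as follows. A curve determines a binary cubic form~$F$, the index form of the maximal order of its two-division algebra, together with a primitive vector~$w$ such that $F(w)$ is composed of primes dividing~$6N_E$. So $w$ is a very good simultaneous approximation to roots of~$F$ at the bad primes and at infinity. Counting the forms and the sets of primes gives $X^{1+\eps}$. If this were nearly sharp, we could find a linear family~$F_s$ with a solution~$w_s$ for many small integer vectors~$s$. We construct a polynomial $P(s;u,v)$, of bounded degree in~$(u,v)$ and of degree in~$s$ proportional to the height of the solutions, which vanishes at all the $(s;w_s)$.

The difficulty is that different solutions approximate at different primes. However, these primes divide the values of one polynomial~$c(s)$, such as the discriminant of~$F_s$, and along $c=0$ the form has a rational root. Imposing vanishing along this divisor serves all the solutions at once, although we lose something when the primes occur to unequal powers. The argument tolerates the loss of anything less than one third of the height, and we show that the family can always be chosen to meet this bound.

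Several older ideas enter. The construction belongs to the method of Thue and Siegel, and it approximates an algebraic function rather than an algebraic number, as Bombieri and Mueller do in \cite{BM}. Grouping solutions into small boxes is the principle of Bombieri and Pila \cite{BP}. Vojta's theorem on moving targets \cite{Vojta} is related, but it needs a fixed set of places and targets of negligible height. Section~\ref{section:6} uses the Wronskian from the proof of Szpiro's inequality over function fields, and ends with a lattice argument in the spirit of Elkies \cite{Elkies}.

The paper is arranged as follows. Section~\ref{section:2} sets up the descent, and Section~\ref{section:3} constructs the auxiliary polynomial. In Section~\ref{section:4} we fix the form and vary the primes, and in Section~\ref{section:5} we vary the form. Section~\ref{section:6} treats a critical case in which the conductor splits into two factors of equal size. Section~\ref{section:7} proves \eqref{eq:main} and \eqref{eq:points}.

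Two limitations should be stated. We argue by contradiction and do not compute~$\delta$, which would be very small. Moreover, the method needs the solutions to be nearly dense among all cubic forms, so it does not approach the exponent~$5/6$.

\section{A binary cubic form associated to an elliptic curve}\label{section:2}
In this section we replace an elliptic curve by a solution of a Thue--Mahler equation, and discard the curves which are rare for simple reasons.

\begin{definition}
A \emph{large family} is a sequence of numbers $X\to\infty$ together with, for each~$X$, a set of at least $X^{1-o(1)}$ elliptic curves of conductor at most~$X$. To \emph{shrink} it is to pass to a subsequence, and to subsets which still form a large family.
\end{definition}

The bound \eqref{eq:main} says that no large family exists. We suppose that one is given. All terms $o(1)$ are uniform over the family. We write $A\la B$ for $A\le X^{o(1)}B$, and $A\approx B$ for $A\la B\la A$. By shrinking, a quantity with $\la1$ possible values can be made constant, and a bounded real quantity can be made to converge uniformly. We do this freely, finitely many times. Recall that a non-zero integer $k=X^{O(1)}$ satisfies $O(1)^{\omega(k)}\la1$, and that $\la1$ integers up to $X^{O(1)}$ are composed of its primes. For a polynomial, $\|\cdot\|$ is the sum of the absolute values of the coefficients.

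Write $E$ as $y^2=f(x)=x^3-27c_4x-54c_6$, where $c_4,c_6$ come from a minimal model. Let $K=\Q[x]/(f)$. Let $F$ be the index form of its maximal order~$\mathcal O_K$, a binary cubic form on $\mathcal O_K/\Z$ of discriminant $D=\disc K$. The class of~$x$ is an integer multiple $\kappa w$ of a primitive vector~$w$, and $\disc f=\kappa^6DF(w)^2$. If $w=(1,0)$ and $F=a_0u^3+a_1u^2v+a_2uv^2+a_3v^3$, then $E$ is the quadratic twist by $\pm\kappa$ of
\begin{align}\label{eq:fw}
y^2=f_w(x)=x^3+a_1x^2+a_0a_2x+a_0^2a_3 .
\end{align}
The covariants $H_F=(a_1^2-3a_0a_2)u^2+\cdots$ and $J_F=(2a_1^3-9a_0a_1a_2+27a_0^2a_3)u^3+\cdots$ satisfy
\begin{align}\label{eq:syzygy}
4H_F^3-J_F^2=27DF^2,\qquad j(E)=j(F,w):=\frac{256H_F(w)^3}{DF(w)^2}.
\end{align}

Call a prime $p\ge5$ \emph{nodal} if $p\,\|\,N_E$. Such a prime does not divide $H_F(w)$, so $F$ has no triple root modulo~$p$, and $p^2\nmid D$. Let $D_1$ be the product of the nodal primes which divide~$D$, let $R$ be the product of the other nodal primes, and let $N_0$ be the product of the remaining primes of~$6N_E$.

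Put $b_p=v_p(F(w))$ if $w$ is a simple root of~$F$ modulo~$p$, and $b_p=0$ otherwise. Put $m=\prod p^{b_p}$. If $w$ is a multiple root modulo~$p$, then $p$ is not nodal, and $p^2\nmid F(w)$ because $\mathcal O_K$ is maximal. Hence
\[
R\mid m,\qquad F(w)/m \text{ divides } N_0,\qquad \gcd(H_F(w),mD_1)=1 .
\]

\begin{lemma}\label{lemma:count}
Given $K$ and $N_E\le X$, there are $\la1$ curves~$E$. After shrinking, $N_0\approx1$ is constant, the $j$-invariants are distinct, and there is a number~$Y$ with $|D|\asymp Y$ and $YR\approx X$.
\end{lemma}
\begin{proof}
By Evertse \cite[Corollary~2]{Evertse}, at most $2\cdot7^{27(2k+3)}$ primitive vectors~$w$ have $F(w)$ composed of $k$ given primes. There are $\la1$ choices for the twist, and the first claim follows.

Let $t_i$ be the product of the additive primes $p\ge5$ with $v_p(D)=i$. Then $|D|Rt_1t_0^2\ll X$. By \cite[Lemma~3.3]{BBP}, there are $O(3^{\omega(t)}Y/t^2)$ cubic fields with $|D|\le Y$ and $t^2\mid D$, for squarefree~$t$. There are $O(Y)$ algebras~$K$ which are not fields, and they have $t_2=1$. So, with all quantities in dyadic ranges, the number of pairs $(K,N_E)$ is
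\[
\la YRt_0/t_2\ll X/(t_0t_1t_2).
\]
This gives the claims about $N_0$ and~$YR$. In particular each curve has a nodal prime, so $j\neq0,1728$. Two curves with the same~$j$ then differ by a quadratic twist unramified outside~$N_0$, and there are $\la1$ such twists.
\end{proof}

Thus $D_1\approx Y$, and $K$ and $R$ determine the curve up to $\la1$ possibilities.

\begin{lemma}\label{lemma:reduction}
All but $O(Y/t^2)$ classes of irreducible integral cubic forms with $|\disc|\le Y$ contain a form of norm $O(Y^{1/4}t^3)$.
\end{lemma}
\begin{proof}
By reduction theory, each class contains a form~$F$ with $a_i\ll Y^{1/4}\tau^{2i-3}$ for some power of two $\tau\ge1$. As $a_0\ne0$, such a box has $O(Y)$ integer points. The $\tau^2$ forms $F(u+kv,v)$ with $0\le k<\tau^2$ lie in a comparable box, so $O(Y/\tau^2)$ classes belong to~$\tau$. Now sum over $\tau\ge t$.
\end{proof}

After shrinking, we are therefore in one of two cases. In the \emph{irreducible case}, every~$F$ is irreducible and $\|F\|\la Y^{1/4}$. In the \emph{reducible case}, every~$F$ is $v(u^2+\epsilon uv-kv^2)$, where $\epsilon\in\{0,1\}$ is constant and $D=\epsilon+4k$. Since $F(1,t)$ has at most three roots modulo a nodal prime, inclusion and exclusion gives an integer $0\le t\la1$ with $F(1,t)$ prime to~$D_1R$. We make $t$ constant and change variables. From now on \emph{$F(1,0)$ is prime to~$D_1R$}.

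We turn to the real place. There is $g\in\SL_2(\R)$, with entries $X^{O(1)}$ and constant on the family, such that $Y^{-1/4}F\circ g$ has norm $\la1$. In the irreducible case we take $g=1$. The normalised form has discriminant $\asymp1$, so its roots are at distance $\approx1$ from each other. Put
\[
W=|g^{-1}w|,\qquad \lambda=\max\Big(0,\log\frac{Y^{1/4}W^3}{|F(w)|}\Big),\qquad h=\lambda+\log m+\tfrac12\log Y .
\]
Then $g^{-1}w$ makes an angle $\la e^{-\lambda}$ with a real root of $F\circ g$, and, up to $o(\log X)$,
\begin{align}\label{eq:third}
2\log W=\tfrac23h-\tfrac12\log Y=\lambda+\log m-\tfrac13h .
\end{align}
We have $h\ge(\frac12-o(1))\log X$ because $R\mid m$. Also $h\le X^{O(1)}$, because $h\ll\log|\Delta_E|+\log(1+|j|)+\log X$, and the Faltings height of~$E$ is $O(N_E\log N_E)$ by Murty and Pasten \cite{MP}. Hence we may shrink so that $h$, $\lambda$ and $\log W$ are constant up to~$o(h)$, and so that either $h/\log X\to\infty$ or $h\ll\log X$. We call the family \emph{high} or \emph{low} accordingly. The \emph{mass} of a squarefree integer~$Q$ is
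\[
M(Q)=\sum_{p\mid Q}b_p\log p .
\]

We will need to round the exponents. Given a small constant $\eps_0>0$, put $\beta=1$ for a low family, and $\beta=\lfloor\eps_0\min h/\log X\rfloor$ for a high one. In both cases $h\asymp_{\eps_0}\beta\log X$. The \emph{rounded exponents} are $b_p'=\beta\lfloor b_p/\beta\rfloor$. Rounding lowers $\log m$ by at most $2\eps_0h$. Since $\prod p^{b'_p/\beta}\le X^{O(1)}$, there are $\la1$ possibilities for the rounded exponents at a given set of bad primes.

\section{An auxiliary polynomial for nearby cubic forms}\label{section:3}
This section contains the Diophantine part of the proof. It makes no use of the large family.

Fix a large integer~$C$. Let $\beta$ be a positive integer depending on~$X$, which either equals~$1$ or tends to infinity. Let $s=(s_1,\dots,s_n)$, with $n=1$ or~$4$. Call a polynomial \emph{moderate} if it has integer coefficients, degree at most~$C$ and norm at most~$X^C$. We are given the following.
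\begin{itemize}
\item A binary cubic form~$F_s$ whose coefficients are moderate and of degree at most one in~$s$.
\item A non-empty set $\Sigma\subset\Z^n\cap[-S,S]^n$, where $S=X^\eta$. For each $s\in\Sigma$ we have $\disc F_s\ne0$, and a primitive vector~$w_s$ with $F_s(w_s)\ne0$.
\item A matrix $g\in\SL_2(\R)$ with entries at most~$X^C$, and a number~$W$ with $|g^{-1}w_s|\le W$ for all $s\in\Sigma$.
\end{itemize}

\begin{definition}
A \emph{root modulo} $c\in\Z[s]$ is a pair of moderate vectors $\va\in\Z[s]^2$ and $\vb\in\Z^2$ such that $c$ divides $F_s(\va)$ in~$\Z[s]$. It \emph{fits} a point $s\in\Sigma$ at a prime $p\mid c(s)$ if $\va(s),\vb$ is a basis modulo~$p$, and $\va(s)$ and~$w_s$ define the same simple root of~$F_s$ modulo~$p$.
\end{definition}

\begin{remark}\label{remark:root}
For a form~$F$ with coefficients~$a_i$, put
\[
\va_F=\big(4a_0a_1a_2-9a_0^2a_3-a_1^3,\ a_0(a_1^2-3a_0a_2)\big).
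\]
If $F=a_0(u-rv)^2(u-r'v)$, then $\va_F=a_0^3(r-r')^2(r',1)$. Hence $\disc F$ divides $F(\va_F)$ in $\Z[a_0,\dots,a_3]$. So $(\va_{F_s},(1,0))$ is a root modulo any divisor of $\disc F_s$, which we call the \emph{discriminant root}. For the pairs $(F,w)$ of Section~\ref{section:2}, it fits at the primes of $\gcd(D_1,m)$ which divide the modulus.
\end{remark}

\begin{definition}
We consider four kinds of \emph{approximation}, each with a \emph{value}.
\begin{enumerate}
\item[(a)] \emph{A fixed prime.} A prime power~$p^b$ which divides every $F_s(w_s)$, and a root modulo~$p^f$ which fits every $s\in\Sigma$ at~$p$, where $b\le C\beta f$. The value is $b\log p$.
\item[(b)] \emph{Moving primes.} A moderate~$c$ without zeros in~$\Sigma$, a root modulo~$c$, a number~$Z$ with $\|c\|\le Z\le X^C$, and numbers $\sigma_1,\dots,\sigma_C\in[0,1]$. For each~$t$ and each $s\in\Sigma$, consider the primes~$p$ not used in~(a) at which the root fits~$s$ and for which $p^{t\beta}\mid F_s(w_s)$. Their product must be at least~$Z^{\sigma_t}$. The value is $\beta\log Z\sum_t\sigma_t^2$.
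\item[(c)] \emph{The real place.} A root $(\zeta(s),1)$ of $F_s\circ g$, with $\zeta$ real for real~$s$, and holomorphic and bounded by~$1$ on the polydisc $|s_l|\le X^{1/C}$. Also a number $\lambda\ge0$ such that $g^{-1}w_s=(u,v)$ satisfies $|u-\zeta(s)v|\le We^{-\lambda}$ for $s\in\Sigma$. The value is~$\lambda$.
\item[(d)] \emph{Fixed places without a chosen root.} Here $\beta\to\infty$, $g=1$, and $F_s(1,0)\ne0$ on~$\Sigma$. We are given a positive integer~$m_*$, prime to the primes used in~(a), and a number $\lambda\ge0$, such that $m_*\mid F_s(w_s)$ and $|F_s(w_s)|\le X^CW^3e^{-\lambda}$ for $s\in\Sigma$. The value is $(\lambda+\log m_*)/3$.
\end{enumerate}
We may use~(a) at any number of distinct primes. In addition we may use (b) and~(c), at most once each, or else (d) once.
\end{definition}

\begin{proposition}\label{prop:aux}
Suppose that the total value~$V$ satisfies
\[
2\log W+C^{-1}\beta\log X\le V\le C\beta\log X .
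\]
If $\eta$ is small enough in terms of~$C$, then the following hold for large~$X$.
\begin{enumerate}
\item[(i)] If $\beta=1$, there is a non-zero $P\in\Z[s;u,v]$, homogeneous in $(u,v)$, of bounded degree and of norm $X^{O(1)}$, with $P(s;w_s)=0$ for all $s\in\Sigma$.
\item[(ii)] If $\beta\to\infty$ and the numbers $j(F_s,w_s)$ are distinct, then $|\Sigma|$ is bounded in terms of~$C$.
\end{enumerate}
\end{proposition}

We need two lemmas.

\begin{lemma}\label{lemma:hensel}
Let $(\va,\vb)$ be a root modulo~$c$, and let $\nu\ge1$. There is $\va^*\in\Z[s]^2$, of degree $O(\nu)$ and norm $X^{O(\nu)}$, such that $c^\nu\mid F_s(\va^*)$ and $(\va^*,\vb)$ fits wherever $(\va,\vb)$ does.
\end{lemma}
\begin{proof}
Write $F_s(\va+y\vb)=\sum g_iy^i$. With $y=g_1t$ and $x=g_0/g_1^2$, this equals
\[
g_1^2(x+t+g_2t^2+g_1g_3t^3).
\]
The bracket has a zero $t=\sum_{i\ge1}\tau_ix^i$, where $\tau_i$ is an integer polynomial in $g_2$ and~$g_1g_3$, of degree less than~$i$ and of norm $O(1)^i$. Take
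\[
\va^*=g_1^{2\nu}\Big(\va+g_1\vb\sum_{i<\nu}\tau_ix^i\Big).
\]
Then $g_0^\nu\mid F_s(\va^*)$ and $\va^*\equiv g_1^{2\nu}\va \pmod{g_0}$. Where the root fits, $g_1$ is a unit.
\end{proof}

\begin{lemma}\label{lemma:curve}
Given $k$ points of~$\C^4$, some irreducible curve~$\Gamma$ contains $\gg k^{1/12}\deg\Gamma$ of them.
\end{lemma}
\begin{proof}
Call the number of points on a variety, divided by its degree, its \emph{ratio}. The points lie on a hypersurface of degree $O(k^{1/4})$, so one component has ratio $\gg k^{3/4}$. A polynomial of degree $O(k^{1/3})$ vanishes at the points of this component without vanishing on it. By B\'ezout's theorem we obtain an irreducible surface, of some degree~$\kappa$, with ratio $\varrho\gg k^{5/12}$. Projecting it birationally into~$\C^3$ shows that the polynomials of degree at most~$\ell$ span a space of dimension $\gg\ell^2\min(\ell,\kappa)$ on it. So we can cut once more, with $\ell\ll k^{1/3}+\varrho^{1/2}$, and obtain a curve of ratio $\gg\varrho/\ell\gg k^{1/12}$.
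\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:aux}]
We choose, in this order, a large integer $d=3d_0+2$, a large integer $C_1=C_1(C,d)$, a large integer~$L$, and a small~$\eta$. Constants in $O(\cdot)$ depend only on~$C$, and those in $O_d(\cdot)$ may also depend on~$d$. A quantity is \emph{negligible} if it is
\[
O_d\big((L^{-1}\log L+\eta L)\beta\log X\big).
\]

\emph{Step 1: the space of polynomials.} For $0\le i\le L$, put
\[
\ell_i=(i+1)C_1\beta,\qquad \nu_i=1+\lfloor(L+i)\beta/(3L)\rfloor .
\]
Let $I_i\subset\Z[s]$ be the ideal of polynomials which vanish to order at least~$\nu_i$ at every point of~$\Sigma$. Let $r_i$ be the rank, modulo~$I_i$, of the polynomials of degree at most~$\ell_i$. Then $r_0\gg\beta^n$ and $r_L\ll_d(L\beta)^n$. So there is an $i<L$ such that $r=r_i$ and $r'=r_{i+1}$ satisfy
\[
r\le r'\le(1+O_d(L^{-1}\log L))r .
\]
Put $I=I_{i+1}$. Choose $r$ monomials of degree at most~$\ell_i$ which are independent modulo~$I_i$. We consider forms~$P$ of degree~$d$ in $(u,v)$ whose coefficients are integer combinations of these monomials.

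Let $T=X^{O_d(\beta)}$ be a parameter. As $g$ acts with determinant one, there are at least $T^{(d+1)r}$ such forms for which the coefficients of $P\circ g$ lie in one cube of side~$T$. Subtracting one of them, we may assume that the cube contains the origin.

\emph{Step 2: the conditions.} Each approximation sorts these forms into classes, so that the difference~$P$ of two forms in one class satisfies the condition stated below. We say that the \emph{cost} is~$\xi$ if the number of classes is at most $\exp((d+1)r'\xi)$. All polynomials below have degree at most $\ell_{i+1}$ in~$s$, by the choice of~$C_1$.

For~(a), take $\va^*$ with $p^b\mid F_s(\va^*)$, of degree $O(\beta)$, and write
\begin{align}\label{eq:expand}
P(s;x\va^*+y\vb)=\sum_{k=0}^dP_k(s)x^{d-k}y^k .
\end{align}
The condition is $P_k\in p^{(d-k)b}\Z[s]+I$. The cost is $\frac d2b\log p$.

For~(b), take $\va^*$ with $c^{C\beta}\mid F_s(\va^*)$ and use \eqref{eq:expand} again. Put
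\[
k_t=\lfloor\sigma_td\rfloor,\qquad \phi_k=\beta\sum_t\max(k_t-k,0).
\]
The condition is $P_k\in c^{\phi_k}\Z[s]+I$. To count the classes, note that $\|P_k\|\le T_1=X^{O_d(\beta)}$. Take one~$P_k$ from each class and add $c^{\phi_k}y$, where $y$ runs over the combinations of our $r$ monomials with integer coefficients in $[0,T_1]$. The sums are distinct modulo~$I$, because $c$ has no zero in~$\Sigma$. Each sum is determined modulo~$I$ by $r'$ fixed Taylor coefficients at points of~$\Sigma$, and these are integers of size at most $2rT_1Z^{\phi_k}(2S)^{\ell_{i+1}}$. So the number of classes of~$P_k$ is at most
\[
Z^{\phi_kr'}\,T_1^{r'-r}\,\big(5r(2S)^{\ell_{i+1}}\big)^{r'} .
\]
Up to a negligible term, the cost is therefore
\[
\beta\log Z\sum_t\frac{k_t(k_t+1)}{2(d+1)} .
\]

For~(c), let $\zeta^*$ be a Taylor polynomial of~$\zeta$, of degree $O(\beta)$, with $|\zeta-\zeta^*|\le e^{-\lambda}$ for $|s_l|\le2S$. Write
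\[
P\circ g=\sum_kP_k(s)(u-\zeta^*v)^kv^{d-k}.
\]
The Taylor coefficients of~$P_k$ at the points of~$\Sigma$ are bounded by a number~$T_2$ with $\log(T_2/T)$ negligible. The condition is that those of order less than $\nu_{i+1}$ are at most $T_2e^{-(d-k)\lambda}$. They range in a real space of dimension~$r'$, so the cost is $\frac d2\lambda+O(1)$.

For~(d), repeated division by~$F_s$ gives
\[
F_s(1,0)^dP=\sum_{k=0}^{d_0}P_k(s;u,v)\,F_s(u,v)^kv^{3(d_0-k)},
\]
where the $P_k$ are quadratic forms over~$\Z[s]$ which depend linearly on~$P$. We require their coefficients to lie in $m_*^{d_0-k}\Z[s]+I$, and to be smaller than the trivial bound by the factor $e^{-(d_0-k)\lambda}$, in the same sense as for~(c). The cost is $\frac{d_0}2(\lambda+\log m_*)+O(1)$. Factors $X^{O_d(1)}$ are harmless here, since $\beta\to\infty$.

Take $\log T$ to be the total cost plus $\beta\log X$. Then there are more forms than classes. We obtain a non-zero~$P$ which satisfies all the conditions, and the coefficients of $P\circ g$ are at most~$T$.

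\emph{Step 3: vanishing.} Fix $s^0\in\Sigma$. The differential of $\gamma\mapsto F\circ\gamma$ at the identity matrix is the Sylvester matrix of the two partial derivatives of~$F$, whose determinant is $\pm3\disc F$. So there is a unique matrix of power series $\gamma(s)$ with
\[
F_s\circ\gamma(s)=F_{s^0},\qquad\gamma(s^0)=1 .
\]
Put $\Delta=3\disc F_{s^0}$, $s=s^0+\Delta^2c(s^0)z$ and $\gamma=1+\Delta\gamma_1$, where $c=1$ if (b) is not used. The equation becomes $\gamma_1=\Psi(z,\gamma_1)$. Here $\Psi$ is a polynomial with integer coefficients of size $X^{O(1)}$, and $\Psi(0,\gamma_1)$ has no terms of degree less than two. Hence $\gamma$ has entries in $\Z[[z]]$, and $g^{-1}\gamma g$ is holomorphic and bounded for $|z|\le X^{-O(1)}$.

Put $w(s)=\gamma(s)w_{s^0}$, and note that $F_s(w(s))$ is constant. We claim that
\begin{align}\label{eq:vanish}
P(s;w(s))\in\Z[[z]]\text{ vanishes to order at least }\nu_{i+1}\text{ at }z=0 .
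\end{align}
Let $a$ be a coefficient of lower order. If (d) is used, we first multiply the series by $F_s(1,0)^d$, which does not affect the claim. Cauchy's inequality gives
\[
\log|a|\le\log T+d\log W+O(\beta\log X).
\]
Each approximation yields a \emph{gain}, by providing a divisor of~$a$ or by improving this bound.

Suppose that a root fits $s^0$ at~$p$, and that $p^b$ divides both $F_s(w(s))$ and $F_s(\va^*)$ in $\Z_p[[z]]$. Write $w(s)=x\va^*+y\vb$ over this ring. Since the root is simple, $F_s(w(s))-x^3F_s(\va^*)$ is $y$ times a unit. Hence $p^b\mid y$.

For~(a), it follows from \eqref{eq:expand} that $p^{db}\mid a$, a gain of $db\log p$. For~(b), note that $c(s^0)$ divides $c(s)$ in $\Z[z]$. Suppose that the root fits at~$p$ and that $p^{t_p\beta}\mid F_{s^0}(w_{s^0})$, with $t_p\le C$. Then
\[
v_p(a)\ge\min_k(\phi_k+kt_p\beta)\ge\beta\sum_{t\le t_p}k_t ,
\]
so the gain is at least $\beta\log Z\sum_tk_t\sigma_t$.

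For~(c), the matrix $\gamma(s)$ carries the chosen root of~$F_{s^0}$ to the chosen root of~$F_s$. Hence $g^{-1}w(s)=(u,v)$ satisfies $u-\zeta^*v\ll We^{-\lambda}$ for $|z|\le X^{-O(1)}$. We replace each~$P_k$ by its Taylor expansion at~$s^0$ in orders less than~$\nu_{i+1}$, and gain $d\lambda$ up to a negligible term. In the same way, (d) gains $d_0(\lambda+\log m_*)$.

In total, the gains exceed the costs by at least $\frac d2V-O(\beta\log X)$. So $a\ne0$ would imply
\[
\tfrac d2(V-2\log W)\le O(\beta\log X),
\]
which is false for large~$d$. This proves \eqref{eq:vanish}, and with it~(i).

\emph{Step 4: the zero estimate.} Suppose that (ii) fails. By Lemma~\ref{lemma:curve}, which is not needed for $n=1$, we may replace $\Sigma$ by a subset before constructing~$P$. Thus $\Sigma$ has bounded size and lies on an irreducible curve~$\Gamma$, and $|\Sigma|/\deg\Gamma$ is as large as we please in terms of $d$ and~$L$.

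By the Sylvester matrix again, there are matrices $A_l(s)$ of polynomials such that the derivations
\[
\mathcal D_l=3\disc(F_s)\,\partial/\partial s_l+(A_l(s)w)\cdot\nabla_w
\]
annihilate $F_s(w)$. For a form $P'(s;w)$, write $\widetilde P'(s;w)=P'(s;\gamma(s)w)$. Under this substitution $\mathcal D_l$ becomes $3\disc(F_s)\partial/\partial s_l$. Our form~$P$ vanishes to order less than~$\nu_i$ at some point of~$\Sigma$. So fewer than~$\nu_i$ of the derivations turn it into a form~$P'$ which does not vanish identically on~$\Gamma$. Its degree in~$s$ is $O_d(L\beta)$. At every point of~$\Sigma$, the series $P'(s;w(s))$ vanishes to order at least $\beta/(3L)-1$.

Let $\mathcal D=\sum\tau_l\mathcal D_l$, where $\tau$ is a polynomial vector field of bounded degree which is tangent to~$\Gamma$ and not identically zero on it. Let $q\le d+1$ be maximal such that
\[
\Omega=P'\wedge\mathcal DP'\wedge\dots\wedge\mathcal D^{q-1}P'
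\]
does not vanish identically on~$\Gamma$. Choose a branch of~$\Gamma$ at each $s^0\in\Sigma$. By the Wronskian criterion, the forms $\widetilde P'(s;\cdot)$ along this branch span a space $\mathcal W_{s^0}$ of dimension~$q$. The matrix~$\gamma$ continues along any path on which $\disc F_s\ne0$. Therefore any two pairs $(F_{s^0},\mathcal W_{s^0})$ are equivalent under $\GL_2(\C)$. As the $j$-invariants are distinct, $w_{s^0}$ is a common zero of $\mathcal W_{s^0}$ for at most $d$ points~$s^0$.

At any other point, evaluation at $w_{s^0}$ is a non-zero coordinate on~$\mathcal W_{s^0}$. Hence $\Omega$ vanishes there to order at least $\beta/(3L)-d-1$. The coordinates of~$\Omega$ have degree $O_d(L\beta)$, so B\'ezout's theorem gives
\[
(|\Sigma|-d)\big(\beta/(3L)-d-1\big)\ll_dL\beta\deg\Gamma .
\]
Since $\beta\to\infty$, this is a contradiction.
\end{proof}

When $\beta=1$, algebraic families of solutions can exist. The next lemma restricts them.

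\begin{lemma}\label{lemma:section}
In the situation of~(i), suppose that $|\Sigma|\approx S^n$. Suppose also that $F_s(w_s)$ divides $m_1c(s)^C$ for all $s\in\Sigma$, where $c\ne0$ is moderate and $m_1=X^{O(1)}$ is a fixed non-zero integer. Then there is a pair $w(s)$ of coprime integer polynomials, of bounded degree and of norm $X^{O(1)}$, with two properties. For $\approx S^n$ points of~$\Sigma$, the vector $w(s)$ is a non-zero multiple of~$w_s$. Moreover, $F_s(w(s))$ has no zero in~$\C^n$ outside $c=0$.
\end{lemma}
\begin{proof}
Some irreducible factor~$P_1$ of~$P$ vanishes at $\approx S^n$ of the points $(s;w_s)$. A hypersurface of bounded degree contains $O(S^{n-1})$ points of~$\Sigma$, so $P_1$ involves $(u,v)$.

Suppose that its degree in $(u,v)$ is at least two. If $P_1$ is not absolutely irreducible, then its rational zeros lie over the zeros of its discriminant, and these are too few. Otherwise, by the theorems of Bertini and Noether, there is a bounded integer direction such that the restriction of~$P_1$ to the line through~$s$ in this direction is irreducible for all~$s$ outside a hypersurface of bounded degree. By Paredes and Sasyk \cite[Theorem~1.1]{PS}, an irreducible $G\in\Z[t,y]$ of bounded degree becomes reducible for only $O((1+\log\|G\|)^6S^{1/2})$ integers $|t|\le S$. So there are $\la S^{n-1/2}$ points, which is again too few.

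Hence $P_1$ is linear, and it defines $w(s)=(u(s),v(s))$. Suppose that $F_s(w(s))$ has a non-constant irreducible factor~$\Psi$ which does not divide~$c$. We may assume that $\Psi\nmid u$. Then $\Psi$ is coprime to $m_1u^3c^C$, but its value divides the value of this polynomial at each of our points. Take the resultant with respect to a variable which occurs in~$\Psi$. Once the other variables are fixed outside a hypersurface, $\Psi(s)$ divides a fixed non-zero integer of size $X^{O(1)}$. This leaves $\la S^{n-1}$ points, a contradiction.
\end{proof}

\section{Varying the primes for a fixed form}\label{section:4}
We return to the large family, and study the primes of~$R$ with the form held fixed. Below, $\eps$ denotes a positive constant.

\begin{lemma}\label{lemma:drop}
Suppose that each curve is assigned a divisor $R_1\ge X^\eps$ of~$R$. After shrinking, $M(R_1)\ge h/3+\log R_1-o(h)$.
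\end{lemma}
\begin{proof}
Shrink so that $R_1\asymp B$ and $M(R_1)/h$ converges. Fix $F$, $R/R_1$, the rounded exponents at the primes of $N_0D_1R/R_1$, and the roots which $w$ approximates at these primes and at infinity. There are $\la X/B$ choices.

By Hensel's lemma, $w$ now lies in a lattice of index at least $m\exp(-M(R_1)-2\eps_0h)$. It also lies in a symmetric parallelogram of area $W^2e^{-\lambda+o(h)}$. The number of primitive vectors in such a region is $\ll1+\text{area}/\text{index}$. By \eqref{eq:third}, this is
\[
\ll1+\exp(M(R_1)-h/3+3\eps_0h).
\]
It must be $\ga B$, and $\eps_0$ is arbitrary.
\end{proof}

\begin{lemma}\label{lemma:move}
Suppose that each curve is assigned a prime $p\mid R$ with $p\asymp B\ge X^\eps$. Let $\nu$ be a fixed positive integer with $B^\nu\ge Y^{1/2}X^\eps$. After shrinking, $(1-1/\nu)M(p)\ge h/3-o(h)$.
\end{lemma}
\begin{proof}
Suppose that $(1-1/\nu)M(p)/h$ tends to a limit less than~$1/3$. Fix the same data as in the last proof, with $R_1=p$. Fix also $b_p'$, and the irreducible factor of~$F$ whose root is approximated at~$p$. Let $(\alpha,1)$ be a root of this factor, and put $K_1=\Q(\alpha)$. For some choice of the data we obtain $\approx B$ curves with distinct primes~$p$. Each determines a prime~$\mathfrak p$ of~$K_1$ of norm~$p$, modulo which $w$ is proportional to $(\alpha,1)$. Let $\mathcal A$ be the set of products of $\nu$ distinct such primes, so that $|\mathcal A|\approx B^\nu$.

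We first find many members of~$\mathcal A$ on a line. Let $\mathfrak b$ run over representatives of the ideal classes, and write each member of~$\mathcal A$ as $\pi\mathfrak b^{-1}$. Put $\Log\pi=(\log|\sigma\pi|)_\sigma$. In the space where these vectors lie, choose a set of points~$t$ which is invariant under the units, is separated by an absolute constant, and comes within distance~$1$ of every point. We take $t$ modulo units, and keep the pairs $(\mathfrak b,t)$ for which one of our generators has $\|\Log\pi-t\|_\infty\le1$. Then the sets
\[
\{\pi\in\mathfrak b\colon\|\Log\pi-t\|_\infty\le2\}
\]
have $\la B^\nu$ elements in total. Indeed, their elements give integral ideals of norm $O(B^\nu)$, each $O(1)$ times.

Let $S=X^\eta$, with $\eta$ small. Since $|\disc K_1|\ll Y$, Minkowski's theorem gives a non-zero $\pi'\in\mathfrak b$ with $|\sigma\pi'|\le e^{t_\sigma}S^{-2}$ for all~$\sigma$. Cut $\mathfrak b$ into progressions of length~$\lfloor S\rfloor$ with difference~$\pi'$. Those which contain one of our generators lie in the above set, so there are $\la B^\nu/S$ of them. Hence there is a progression $\pi_s=\pi_0+s\pi'$ such that the ideals $\mathfrak a_s=\pi_s\mathfrak b^{-1}$ are distinct members of~$\mathcal A$ for all~$s$ in a set~$\Sigma$ of size $\approx S$.

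A prime which divides two of these ideals has norm greater than~$S$, so it divides $\pi'\mathfrak b^{-1}$ and hence all of them. Each $\mathfrak a_s$ therefore has a prime factor~$\mathfrak p_s$ which divides neither $\pi'\mathfrak b^{-1}$ nor any of the others. Let $w_s$ and $p_s$ belong to the corresponding curve, and put
\[
F_s=F,\qquad c(s)=\frac{N\pi_s}{N\mathfrak b},\qquad E_\sigma=\frac{\sigma\pi'}{\sigma\pi_s}c(s),\qquad\va=F(1,0)\sum_\sigma E_\sigma\cdot(\sigma\alpha,1).
\]
Here $c\in\Z[s]$ and $\|c\|\ll B^\nu$. The polynomials $E_\sigma$, and $E_\sigma E_\tau/c$ for $\sigma\ne\tau$, have algebraic integer coefficients. So $(\va,(1,0))$ is a root modulo~$c$. It fits $s$ at~$p_s$. Indeed, $E_\sigma(s)$ is a unit for the $p_s$-adic embedding given by~$\mathfrak p_s$, and it is divisible by~$p_s$ for the other $p_s$-adic embeddings.

We now use~(b), with $Z\asymp B^\nu$, and with $\sigma_t=1/\nu-o(1)$ for $t\le b_p'/\beta$ and $\sigma_t=0$ otherwise. At the fixed primes we use~(a) with the rounded exponent~$b$, $f=b/\beta$ and a constant root. We use~(c) with a constant root, after composing $g$ with a rotation. Here and below, $\lambda$ is lowered by~$o(h)$, and (c) is omitted if $\lambda=o(h)$. The total value is at least
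\[
\lambda+\log m-(1-1/\nu)M(p)-3\eps_0h .
\]
By \eqref{eq:third}, Proposition~\ref{prop:aux} applies when $\eps_0$ is small. For a high family this is a contradiction.

For a low family, Lemma~\ref{lemma:section} gives a map $w\colon\mathbb P^1\to\mathbb P^1$. It has degree $k\ge1$, because the $j$-invariants are distinct. By the Riemann--Hurwitz formula, the three roots of~$F$ have at least $k+2$ preimages. These lie among the zeros of~$c$ and the point~$\infty$. If $c$ is cubic, then $F$ is irreducible, so the rational point~$\infty$ is not a preimage. Hence $k=1$. So $F(w(s))$ has simple zeros, and it divides $Ac(s)$ for a non-zero integer $A=X^{O(1)}$. But $p_s\,\|\,c(s)$, while $p_s^2\mid F(w_s)$ by Lemma~\ref{lemma:drop}. Thus $\approx S$ distinct primes divide~$A$, which is absurd.
\end{proof}

\begin{proposition}\label{prop:R}
After shrinking, either $R\approx1$, or $R\approx Y^\rho$ with $0<\rho\le1/2$ and
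\[
M(R)\ge(1+2\rho)h/3-o(h).
\]
\end{proposition}
\begin{proof}
Since $M(R)\le h$, Lemma~\ref{lemma:drop} shows that $R$ cannot have four coprime divisors exceeding~$X^\eps$. So after shrinking $R\approx p_1\cdots p_k$, where $k\le3$ and the primes satisfy $p_i\approx X^{\varpi_i}$ with $\varpi_i>0$. Let $Y\approx X^y$, and suppose that $k\ge1$.

Apply Lemma~\ref{lemma:move} to~$p_i$, with the least~$\nu$ such that $\nu\varpi_i>y/2$. It shows that $\nu\ge2$. Hence $y>0$, and $\rho_i=\varpi_i/y$ satisfies $2\rho_i\le1/(\nu-1)\le1$. It also shows that $M(p_i)\ge(1+2\rho_i)h/3-o(h)$. With $\rho=\sum\rho_i$, we get $M(R)\ge(k+2\rho)h/3-o(h)$. If $k\ge2$, then $M(R)\le h$ gives $\rho\le1/2$.
\end{proof}

\section{Varying the form}\label{section:5}
We now fix $R$ and a divisor~$Q$ of~$D_1$, and let the remaining primes of~$D_1$ move with the form. For $t\ge1$, let $x_t$ be the sum of $\log p$ over the primes of $D_1/Q$ with $b_p\ge t$, and let $y_t$ be the sum over those with $b_p<t$. Define the \emph{loss}
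\[
\Lambda(Q)=\sum_{t\ge1}\frac{x_ty_t}{x_t+y_t}=M(D_1/Q)-\sum_{t\ge1}\frac{x_t^2}{\log(D_1/Q)} .
\]
It does not increase when primes are added to~$Q$.

Let $r \bmod QR$ be such that $(r,1)$ is the double root of~$F$ modulo the primes of~$Q$, and is proportional to~$w$ modulo~$R$. Then $F$ belongs to the lattice of cubic forms
\[
\mathcal L(Q,R,r)=\{G\colon G(r,1)\equiv0 \bmod QR,\ \ \partial_uG(r,1)\equiv0\bmod Q\},
\]
which has index $Q^2R$. We make the assumption
\begin{align}\label{eq:sizes}
\begin{cases}
Q^2R\le YX^{-\eps}\ \text{ and }\ QR\le Y^{3/4}X^{-\eps}&\text{in the irreducible case},\\
QR\le YX^{-\eps}&\text{in the reducible case}.
\end{cases}
\end{align}

\begin{lemma}\label{lemma:basis}
In the irreducible case, assume \eqref{eq:sizes}, and let $\theta>0$ be small in terms of~$\eps$. After shrinking, every $\mathcal L(Q,R,r)$ has a basis of vectors of length $O(B_0)$, where $B_0=Y^{1/4}X^{-4\theta}$.
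\end{lemma}
\begin{proof}
Let $Q\asymp Q_0$ and $R\asymp R_0$. A lattice without such a basis has a non-zero dual vector of length at most~$1/B_0$. By Minkowski's second theorem and transference, the number of its points of norm $\la Y^{1/4}$ is then $\la Y/(Q^2R)$ times the number of such dual vectors. So it suffices to show that the total number of these dual vectors, over all $(Q,R,r)$, is $\ll(Q_0R_0)^2X^{-\theta}$.

Write a dual vector in lowest terms as $(k_0,\dots,k_3)/(Q'R')$, with $Q'\mid Q$ and $R'\mid R$. The form
\[
G=k_0u^3+3k_1u^2v+3k_2uv^2+k_3v^3
\]
is a non-zero multiple of $(u+rv)^2$ modulo each prime of~$Q'$, and of $(u+rv)^3$ modulo each prime of~$R'$. So it determines $r \bmod Q'R'$, and $(G,Q',R')$ arises from $\ll(Q_0R_0)^2/(Q'R')^2$ triples $(Q,R,r)$. We count the $(G,Q',R')$ with $Q'$ and $R'$ in dyadic ranges. Here $\|G\|\ll B=Q'R'/B_0$.

There are $O(B)$ forms~$G$ with a triple root, and they contribute $O(BQ'R')$. There are $O(B^2)$ other singular forms. For these, $R'$ divides a non-zero coefficient of~$H_G$, so they contribute $\la B^2Q'$.

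If $G$ is non-singular, then $Q'R'\mid\disc G$, and we need only count the forms. We have $k_2^3\equiv k_0k_3^2$ and $k_1^2\equiv k_0k_2$ modulo~$R'$. There are $O(B^3)$ forms with $k_2^3=k_0k_3^2$. Otherwise $k_0,k_2,k_3$ leave $\la1$ choices for~$R'$, and then $\la1+B/R'$ choices for~$k_1$. So these forms contribute $\la B^3+B^4/R'$.

After division by $(Q'R')^2$, the total is
\[
\la\frac1{B_0}+\frac{Q_0}{B_0^2}+\frac{Q_0R_0}{B_0^3}+\frac{Q_0^2R_0}{B_0^4},
\]
and this is $O(X^{-2\theta})$ by \eqref{eq:sizes}.
\end{proof}

\begin{proposition}\label{prop:loss}
Suppose that each curve is assigned a divisor~$Q$ of~$D_1$ which satisfies \eqref{eq:sizes}. After shrinking, $\Lambda(Q)\ge h/3-o(h)$.
\end{proposition}
\begin{proof}
Suppose that $\Lambda(Q)/h$ tends to a limit less than~$1/3$. Take $\eps_0$ and $\theta$ small, and then an integer~$C'$ so large that
\[
U=\prod_pp^{\lfloor b_p/(C'\beta)\rfloor}\le X^\theta .
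\]
Add to~$Q$ the primes of $\gcd(U,D_1)$. This preserves our assumptions, with a smaller~$\eps$. Shrink so that $Q\asymp Q_0$ and $R\asymp R_0$, and so that $x_{t\beta}/\log X$ converges for $t\le C'$. Fix $Q$, $R$ and the rounded exponents at the primes of~$N_0QR$. These determine~$U$. Let $S=X^\eta$, with $\eta\le\theta$ small.

We divide the forms into cells. In the irreducible case, fix also~$r$, and let $G_1,\dots,G_4$ be a basis as in Lemma~\ref{lemma:basis}. Partition the lattice into cells
\[
F_s=F_0+U\sum_{l=1}^4s_lG_l,\qquad0\le s_l<S .
\]
In each lattice $\la Y/(Q^2RS^4)$ cells are needed, and there are $\ll(Q_0R_0)^2$ lattices.

In the reducible case, the coefficient~$k$ in $v(u^2+\epsilon uv-kv^2)$ lies in one residue class modulo~$Q$, and $k\ll Y$. Partition this class into $O(Y/(QS))$ cells $k=k_0+sQRU$, with $0\le s<S$.

In both cases there are $\la X/S^n$ cells in all, where $n=4$ or~$1$. So one cell carries a set~$\Sigma$ of $\approx S^n$ distinct points~$s$ which come from curves of the family. We may assume that the vectors~$w_s$ approximate the same root modulo each prime of~$RU$, and the same branch of the real roots. We move the origin to a point of~$\Sigma$.

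We use~(a) at the primes of $QRU$, with the rounded exponents. If $p\mid U$, we take $f=v_p(U)$ and a constant root, which is possible since $F_s\equiv F_0\bmod U$. If $p\nmid U$, then $b_p<C'\beta$, and we take $f=1$. The root is $(r,1)$ for $p\mid R$, and the discriminant root for $p\mid Q$. The primes of~$N_0$ which do not divide~$U$ have mass~$o(h)$, and we ignore them.

We use~(b) with the discriminant root, $c=\disc(F_s)/Q\in\Z[s]$, $Z\approx Y/Q$, and $\sigma_t=\min_\Sigma x_{t\beta}/\log Z$. As $x_t$ is non-increasing in~$t$, the value is at least
\[
M(D_1/Q)-\Lambda(Q)-(\beta-1)\log X-o(h).
\]

For $|s_l|\le X^\theta$, the form $Y^{-1/4}F_s\circ g$ differs from its value at $s=0$ by $O(X^{-\theta})$. So its roots are holomorphic there, and (c) applies after a rotation.

The total value is at least $\lambda+\log m-\Lambda(Q)-4\eps_0h$. By \eqref{eq:third}, Proposition~\ref{prop:aux} applies, and for a high family we have a contradiction.

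For a low family, take $w(s)$ from Lemma~\ref{lemma:section}. The forms~$F_s$ with $c(s)\ne0$ are exactly the forms $F_0\circ\exp A$, with $A$ in a complex vector space of matrices. This is the space of all matrices in the irreducible case. It is a line in the reducible case, as one sees by completing the square. The holomorphic map $A\mapsto(\exp A)w(s)\in\mathbb P^1$ omits the three roots of~$F_0$, so it is constant by Picard's theorem. Then $j(F_s,w(s))$ is constant, a contradiction.
\end{proof}

\section{The critical case $Q\approx Y^{1/2}$}\label{section:6}
When $Q\approx Y^{1/2}$, the lattices of the last section have about one point each in the relevant range. This section deals with that boundary.

\begin{proposition}\label{prop:critical}
There is no large family in the irreducible case with $R\approx1$ and the following properties. Each curve has a divisor $Q\approx Y^{1/2}$ of~$D_1$ and an integer~$b$ such that $Q^b\mid m$ and $b\log Q/h\to\mu\ge2/3$. If $\mu=2/3$, then moreover $M(D_1/Q)=o(h)$, and $Q$ has a prime factor $q\approx Q$ with $b_q=b$.
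\end{proposition}

Suppose that such a family is given, and make $R$ constant.

\begin{lemma}\label{lemma:cluster}
Let $\eta>0$. There are a family~$F_s$ as in Section~\ref{section:3}, with $Q\mid\disc F_s$ in $\Z[s]$, and a set $\Sigma\subset[-X^\eta,X^\eta]^n$ with $|\Sigma|\to\infty$, such that the following holds. The pairs $(F_s,w_s)$ for $s\in\Sigma$ arise, by substitutions $u\mapsto u+tv$ with integers $|t|\le X^\eta$, from distinct curves which have the same~$Q$ and the same rounded exponents at the primes of~$N_0QR$.
\end{lemma}
\begin{proof}
Put $S=X^{\eta/5}$. After shrinking, either all or none of the lattices $\mathcal L(Q,1,r)$ which occur have a non-zero vector of length at most $Y^{1/4}/S$.

In the first case, cut each lattice into progressions of length~$\lfloor S\rfloor$ along such a vector. A progression which contains a form of the family contains $\gg S$ non-singular forms of norm $\la Y^{1/4}$. A non-singular form of content~$\kappa$ lies in $\la\kappa$ of the lattices. So $\la Y/S$ progressions are needed, and one of them carries $\ga S$ curves.

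In the second case, take $0\le r<Q$. There are $\la Y/S$ pairs $(Q,\lfloor r/S\rfloor)$, so $\ga S$ curves share one of them. Substitutions with $|t|\le S$ move their forms into a single lattice. The new forms have norm $\la Y^{1/4}S^3$, so their coordinates in a reduced basis are $\la S^4$.

In both cases, fixing the exponents and removing repeated points~$s$ costs a factor $\la1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:critical} for a high family]
Here $b=O(\beta)$ and $2\log W=\frac23h+o(h)$. If $\mu>2/3$, we use~(a) at the primes of~$Q$, with the discriminant root and the exponent~$b$ rounded down. The value is at least $(\mu-3\eps_0)h$.

If $\mu=2/3$, we use~(a) at~$q$ alone, and (d) at infinity and at the primes of $N_0QR/q$. These places carry the remaining third of~$h$, so the value is at least $(\frac23+\frac19-3\eps_0)h$. In both cases Proposition~\ref{prop:aux}(ii) contradicts Lemma~\ref{lemma:cluster}.
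\end{proof}

For a low family, we make $b$ constant. The definition of~$h$ gives
\[
M(D_1/Q)+\tfrac12\log Y\le(1-\mu+o(1))h .
\]
After shrinking, there are thus two possibilities. Either
\begin{align}\label{eq:szpiro}
M(D_1/Q)+\tfrac12\log Y\le h/3-\eps\log X
\end{align}
for some $\eps>0$, or else $\mu=2/3$ and $h=(\frac32+o(1))\log Y$.

\begin{proof}[Proof of Proposition~\ref{prop:critical} under \eqref{eq:szpiro}]
We choose, in this order, a small $\eps_1>0$, a large~$L$, a large~$\ell$, and a small~$\eta$. Take a large but bounded number of the points from Lemma~\ref{lemma:cluster}. Passing to a subset~$\Sigma$, we may assume that $\Sigma$ lies on an irreducible variety~$\Gamma$ of positive dimension, and that
\begin{align}\label{eq:dense}
\text{a polynomial of degree at most $\ell+3\deg\Gamma$ vanishing on $\Sigma$ vanishes on $\Gamma$.}
\end{align}
Indeed, start from $\Gamma=\C^n$. As long as \eqref{eq:dense} fails, intersect with an offending hypersurface and keep the component with the most points. All degrees are bounded in terms of~$\ell$, so we never reach a single point if we start with enough points. Below, constants in $O(\eta)$ may depend on $\ell$ and on~$|\Sigma|$.

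We first interpolate the vectors~$w_s$. Lemma~\ref{lemma:hensel}, applied to the discriminant root, gives $\va^*$ of bounded degree~$C_1$ such that $\va^*(s)$ is a unit multiple of $w_s$ modulo~$Q^b$. Let $r_i$ be the rank on~$\Sigma$ of the polynomials of degree at most~$iC_1$. Choose $i<L$ with $r_{i+1}\le(1+O(L^{-1}\log L))r_i$, and choose $r=r_i$ such monomials which are independent on~$\Sigma$.

Consider pairs $w(s)$ of combinations of these monomials, with integer coefficients in $[0,T]$, where $T=Q^b/(WX^{\eps_1})$. Sort them by the values of $\det(w(s),\va^*(s))$ modulo~$Q^b$ on~$\Sigma$. There are at most $(Q^bX^{\eps_1})^r$ classes, so one class has at least $(T/(WX^{2\eps_1}))^r$ members. This is a large number, since $Q^b\ga W^2Y^{1/2}$ by \eqref{eq:third}.

For the difference $w(s)$ of two members, $\det(w(s),w_s)$ is divisible by~$Q^b$ and smaller than~$Q^b$, so it is zero. The second coordinate of~$w_s$ is non-zero, so these differences lie in a space of dimension at most~$r$. Hence two members are at distance $O(WX^{2\eps_1})$. We obtain a polynomial vector with
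\[
w(s)=\kappa_sw_s\quad(s\in\Sigma),\qquad \kappa_s\in\Z,\quad|\kappa_s|\le X^{3\eps_1},
\]
where not all $\kappa_s$ vanish. In fact at least two are non-zero. Otherwise, the product of $w(s)$ with a suitable linear polynomial would contradict \eqref{eq:dense}.

Now put
\[
\Phi=F_s(w(s)),\quad x=H_{F_s}(w(s)),\quad y=J_{F_s}(w(s)),\quad\Delta=\disc(F_s)\Phi^2,
\]
and $\Omega=3y\,dx-2x\,dy$. We take $\ell$ larger than the degrees of all of these. From \eqref{eq:syzygy},
\begin{align}\label{eq:wronskian}
y\,\Omega=27(x\,d\Delta-3\Delta\,dx),\qquad4x^2\Omega=27(y\,d\Delta-2\Delta\,dy).
\end{align}

Fix $s\in\Sigma$ with $\kappa_s\ne0$. Consider the tuples $(\tau,(c_{s'})_{s'\in\Sigma})$ such that
\begin{align}\label{eq:interp}
\partial_\tau G(s)=\sum_{s'\in\Sigma}c_{s'}G(s')\qquad\text{whenever }\deg G\le\ell .
\end{align}
By Cramer's rule, the space of solutions is spanned by integer tuples of size $X^{O(\eta)}$. By \eqref{eq:dense}, its projection to~$\tau$ contains the tangent space of~$\Gamma$ at~$s$. We claim that $\Omega(\tau)=0$ for each of these integer tuples.

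Up to factors $X^{O(\eps_1)}$, we have on~$\Sigma$ the bounds
\[
|x|\le e^{2h/3},\qquad|y|\le e^h,\qquad|\Delta|\le Ym^2 .
\]
By \eqref{eq:interp}, the derivatives along~$\tau$ satisfy the same bounds. As $H_F$ and $J_F$ have no common root, one of the first two bounds is attained at~$s$, up to the same factors. So \eqref{eq:wronskian} gives
\[
|\Omega(\tau)|\le Ym^2e^{-h/3}X^{O(\eps_1)}.
\]

Let $m_0$ be the part of~$m$ at the primes of~$N_0QR$, which is the same for all points of~$\Sigma$. By \eqref{eq:interp}, it divides $\partial_\tau\Phi(s)$. Hence $Qmm_0$ divides both $\Delta(s)$ and $\partial_\tau\Delta(s)$. Since $H_F(w)$ is prime to~$Qm$, the second identity in \eqref{eq:wronskian} shows that $Qmm_0$ divides $4\kappa_s^4\Omega(\tau)$. But $\log(m/m_0)=M(D_1/Q)$, so \eqref{eq:szpiro} forces $\Omega(\tau)=0$ when $\eps_1$ is small.

Thus $\Omega$ vanishes on the tangent space of~$\Gamma$ at every point of~$\Sigma$, the points with $\kappa_s=0$ being trivial. Let $k\le3$ be the codimension of~$\Gamma$. By taking projections, we find polynomials $f_1,\dots,f_k$ of degree at most $\deg\Gamma$ which vanish on~$\Gamma$ and have independent differentials at its generic point. Then $\Omega\wedge df_1\wedge\dots\wedge df_k$ vanishes on~$\Sigma$, and so on~$\Gamma$ by \eqref{eq:dense}. Hence $\Omega$ restricts to zero on~$\Gamma$. By \eqref{eq:wronskian}, $x^3/\Delta$ is constant there. So two of our curves have the same $j$-invariant, a contradiction.
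\end{proof}

In the remaining case $b=2$ and $m\approx q^2$. So the discriminant is $q^5$ times a factor of size $\approx q$, where $q\approx X^{1/2}$. Algebraic families of such curves do exist, and we argue directly.

\begin{proof}[Proof of Proposition~\ref{prop:critical} in the remaining case]
After an integer translation, the cubic~$f_w$ of \eqref{eq:fw} has roots $q\xi_1,q\xi_2,q\xi_3$ with $|\xi_i|\la1$. Its discriminant is $\approx q^6$, so the $\xi_i$ are at distance $\approx1$ from each other. The discriminant is divisible by~$q^5$, and there is no triple root modulo~$q$. So $f_w'$ has a zero in~$\Z_q$ at which $f_w$ is divisible by~$q^5$. Let $q\sigma\in[0,q^2)$ be its residue modulo~$q^2$. Expanding around this zero, we find that
\[
G(u,v)=q^{-1}\prod_i\big(qu+(\sigma-\xi_i)v\big)=q^2u^3+g_1u^2v+g_2uv^2+g_3v^3
\]
has integer coefficients, and that
\begin{align}\label{eq:cone}
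g_2^2\equiv4g_1g_3\pmod q .
\end{align}
The form~$G$ has discriminant $\approx Y$, and its class determines~$K$. By Lemma~\ref{lemma:reduction}, we may assume that $\|G\circ\gamma\|\la q^{1/2}$ for some $\gamma\in\GL_2(\Z)$.

We claim that $\la1$ curves have given values of $q$ and~$\lfloor\sigma\rfloor$. Let $\gamma$ belong to one of them. Its composite with the unimodular map $(u,v)\mapsto q^{-1/2}(qu+\sigma v,v)$ has entries $\la1$. Hence all these curves satisfy $\|G\circ\gamma\|\la q^{1/2}$ with the same~$\gamma$, and the primitive vector $\gamma^{-1}(1,0)$ has length $\approx q^{1/2}$. Every form $G\circ\gamma$ takes the value~$q^2$ at this vector. So the difference of two of them is a fixed primitive linear form of norm $\approx q^{1/2}$ times an integral quadratic form of norm $\la1$. This proves the claim.

Put $S=X^{1/40}$. There are $\la X/S$ pairs $(q,\lfloor\sigma/S\rfloor)$, so one of them carries $\ga S$ curves. By the claim, four of these curves have parameters $\sigma_1,\dots,\sigma_4$ at distance $\approx S$ from each other. Let $G_1,\dots,G_4$ be their forms, and let $d_{il}\in\Z$ be the discriminant of the quadratic form $(G_i-G_l)/v$. By \eqref{eq:cone}, the matrix $(d_{il})$ is congruent modulo~$q$ to a Gram matrix of four vectors in a space of dimension three. So $q\mid\det(d_{il})$.

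On the other hand, the product formula for~$G$ gives
\[
d_{il}=-3(\sigma_i-\sigma_l)^4+O(S^3X^{o(1)}).
\]
Let $A_1,A_2,A_3$ be the products $(\sigma_i-\sigma_l)(\sigma_{i'}-\sigma_{l'})$ for the three pairings of the four indices. Then
\[
\det\big((\sigma_i-\sigma_l)^4\big)=8A_1^2A_2^2A_3^2(A_1^2+A_2^2+A_3^2)\approx S^{16}.
\]
Hence $0<|\det(d_{il})|<q$, a contradiction.
\end{proof}

\section{The number of elliptic curves of bounded conductor}\label{section:7}
It remains to show that one of the preceding arguments always applies.

\begin{theorem}\label{theorem:main}
There is a constant $\delta>0$ such that the number of elliptic curves over~$\Q$ of conductor at most~$X$ is $O(X^{1-\delta})$.
\end{theorem}
\begin{proof}
Otherwise there is a large family, and by Proposition~\ref{prop:R} we may assume that $R\approx Y^\rho$ with $0\le\rho\le1/2$. Define the \emph{size} of a divisor~$Q$ of~$D_1$ to be $\log Q/\log D_1$. Order the primes of~$D_1$ so that $b_p$ is non-increasing, and let $\tau_t$ be the size of the product of those with $b_p\ge t$. Thus $M(D_1)=\log D_1\sum_t\tau_t$. If $Q$ is the product of an initial segment and has size~$\sigma$, then
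\begin{align}\label{eq:layers}
\frac{\Lambda(Q)}{\log D_1}=\sum_{\tau_t>\sigma}\frac{(\tau_t-\sigma)(1-\tau_t)}{1-\sigma}\le\sum_{\tau_t>\sigma}\tau_t(1-\tau_t).
\end{align}

Suppose first that $\rho>0$. Let $Q$ be the longest initial segment of size at most $(1-\rho)/2-\eps$. It satisfies \eqref{eq:sizes}, with a smaller~$\eps$. Every $\tau_t$ in \eqref{eq:layers} exceeds $(1-\rho)/2-\eps$, and $M(D_1)\le h-M(R)$. So Proposition~\ref{prop:R} gives
\[
\Lambda(Q)\le\Big(\frac{1+\rho}2+\eps\Big)\cdot\frac{2(1-\rho)}3h+o(h)\le\Big(\frac{1-\rho^2}3+\eps\Big)h .
\]
For small~$\eps$, this contradicts Proposition~\ref{prop:loss}.

Now let $R\approx1$. Let $Q_+$ be the shortest initial segment of size greater than~$1/3$. Let $q$ be its last prime, and put $Q_-=Q_+/q$ and $b=b_q$. We may assume that the sizes of $Q_-$ and~$Q_+$ tend to limits $\sigma_-\le1/3\le\sigma$, and that $b\log Q_+/h\to\mu$.

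If $\sigma<1/2$, or if $\sigma=1/2$ in the reducible case, then $Q_+$ satisfies \eqref{eq:sizes}. For $\sigma\le\tau\le1$ we have
\[
\frac{(\tau-\sigma)(1-\tau)}{(1-\sigma)\tau}\le\frac{1-\sqrt\sigma}{1+\sqrt\sigma}<0.27 .
\]
So $\Lambda(Q_+)\le0.28h$, contrary to Proposition~\ref{prop:loss}.

We may therefore assume that $\sigma\ge1/2$. The divisor~$Q_-$ satisfies \eqref{eq:sizes}. The terms which contribute to $\Lambda(Q_-)$ are those with $t\le b$, and they have $\tau_t\ge\sigma-o(1)$. Hence
\begin{align}\label{eq:mu}
h/3-o(h)\le\Lambda(Q_-)\le\mu(1-\sigma)h+o(h).
\end{align}
If $\sigma>1/2$, this gives $\mu>2/3$. Then $D_1/Q_+$ satisfies \eqref{eq:sizes}. For this divisor $y_t=0$ whenever $t\le b$, so
\[
\Lambda(D_1/Q_+)\le M(Q_+)-b\log Q_+\le(1-\mu+o(1))h .
\]
This contradicts Proposition~\ref{prop:loss} once more.

Finally, let $\sigma=1/2$ in the irreducible case. Then $\mu\ge2/3$ by \eqref{eq:mu}. If $\mu=2/3$, then \eqref{eq:mu} shows that the $b$ terms of the first sum in \eqref{eq:layers} for~$Q_-$ have mean $1/4-o(1)$. Each of them is at most $(1-\sigma_-)/4+o(1)$, so $\sigma_-=0$ and $q\approx Q_+$. Each is also at most $1/4-(\tau_t-1/2)^2$. So the mean of $|\tau_t-1/2|$ over $t\le b$ tends to zero, which says that $M(D_1/Q_+)=o(h)$. Thus $Q=Q_+$ has all the properties excluded by Proposition~\ref{prop:critical}. Hence no large family exists.
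\end{proof}

We conclude by returning to the punctured universal elliptic curve.

\begin{corollary}
The bound \eqref{eq:points} holds for some $\delta>0$.
\end{corollary}
\begin{proof}
Let $S$ now be the set of primes dividing~$6N_E$, and let $r$ be the rank of~$E(\Q)$. To an $S$-integral point $(x,y)$ of the model $y^2=x^3+ax+b$ of Section~\ref{section:2}, the descent map of \cite{Kim} attaches the quartic
\[
u^4-6xu^2-8yu-(3x^2+4a),
\]
whose discriminant is $2^8$ times that of the model. The differences of its roots are $S$-units in its splitting field, which has bounded degree and discriminant $X^{O(1)}$. By the bounds of Gy\H{o}ry and Yu \cite{GY} for the $S$-unit equation, their ratios have logarithmic height $X^{O(1)}$. So does the discriminant, by \cite{MP}. Since $x$ is a constant multiple of the sum of the squares of the differences, the canonical height of the point is at most some $h_0=X^{O(1)}$.

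By Helfgott and Venkatesh \cite[Theorem~3.8]{HV}, the number of $S$-integral points of canonical height at most~$h_0$ is
\[
\ll O(1)^{|S|}(1+\log h_0)^2\,1.33^r\la2^{r/2}.
\]
Two-descent gives $2^r\la\#\mathrm{Cl}(K)[2]$. This is $\la1$ by genus theory if $K$ is not a field, and it has bounded average over cubic fields ordered by discriminant, by Bhargava \cite{Bhargava}. By the proof of Lemma~\ref{lemma:count}, each~$K$ belongs to $\la X/|D|$ curves. Hence $\sum_{N_E\le X}2^r\la X$. The Cauchy--Schwarz inequality and Theorem~\ref{theorem:main} now bound the left side of \eqref{eq:points} by $X^{1-\delta/2+o(1)}$.
\end{proof}

\end{document}
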